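\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{cl}{Claim}
\newtheorem*{cor}{Corollary}

\newcommand{\Sp}{{\mathbb S}^3}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\zb}{\bar z}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newcommand{\pf}{\medskip{\bf Proof.} }
\newcommand{\epf}{\hfill$\diamondsuit$\medskip}

\begin{document}

\title[Area of embedded minimal surfaces]{A power saving in the area bound for embedded minimal surfaces of the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choi and Wang proved in 1983 that the area of a closed embedded minimal surface of the round three-sphere is at most linear in its genus $\gamma$. We lower the exponent: the area is at most $C(\gamma+1)^{1-\varepsilon}$, where $C$ and $\varepsilon>0$ are absolute constants. As a consequence, the Morse index and the total curvature of these surfaces grow at least like a power of the area with exponent larger than one. The proof uses no eigenvalue estimate. It rests on an almost monotone quantity, obtained by smoothing the tangent planes of the surface with the heat kernel of the ambient sphere.
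\end{abstract}

\maketitle

Let $\Sigma$ be a smooth closed embedded minimal surface of the unit sphere $\Sp$. Such a surface is connected and orientable. We denote by $\gamma$ its genus, by $|\Sigma|$ its area and by $A$ its second fundamental form. The Gauss equation and the Gauss--Bonnet formula give
\begin{equation}\label{GB}
E(\Sigma):=\int_\Sigma\left(|A|^2+2\right)=4|\Sigma|+8\pi(\gamma-1)\,.
\end{equation}
Up to isometries, the only examples with $\gamma\le 1$ are the equator (Almgren \cite{Alm}) and the Clifford torus (Brendle \cite{Bre}). Lawson \cite{Law} found examples in every genus, and their areas are unbounded. Other families of large area were obtained by gluing, see for instance Wiygul \cite{Wiy}. We are interested in how fast the area can grow with the genus.

\medskip The classical answer goes through the first eigenvalue of the Laplacian. Choi and Wang \cite{CW} showed that $\lambda_1(\Sigma)\ge 1$, and they deduced from the inequality of Yang and Yau \cite{YY} that
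\begin{equation}\label{CW}
|\Sigma|\le 8\pi(\gamma+1)\,.
\end{equation}
This bound underlies the compactness theorem of Choi and Schoen \cite{CS}. Refinements of the Yang--Yau inequality (Karpukhin--Vinokurov \cite{KV}, Ros \cite{Ros}) improve its constant in large genus. But the supremum of $\lambda_1$ among metrics of unit area does grow linearly with the genus (see \cite{BBD,HM}). Therefore this route cannot improve the exponent, even if one grants Yau's conjecture that $\lambda_1(\Sigma)=2$. We know of no bound in the literature with a smaller power of $\gamma$. We prove the following~:

\begin{theo}\label{main}
There are absolute constants $\delta>0$ and $C>0$ such that every closed embedded minimal surface $\Sigma\subset\Sp$ of genus $\gamma$ satisfies
$$|\Sigma|^{1+\delta}\le C(\gamma+1)\,.$$
\end{theo}

Embeddedness is necessary, since immersed minimal tori can have arbitrarily large area \cite{Law}. Our constants are effective, but we have not computed them, and we do not determine the best exponent. It satisfies $\delta\le 1$. Indeed, Lawson's surface $\xi_{m,m}$ has genus $m^2$ and contains a union of great circles which is $O(1/m)$-dense in $\Sp$, so that its area is at least a constant times $m$ by the monotonicity formula.

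\medskip Savo \cite{Sav} proved that the Morse index of a closed orientable minimal surface of genus $\gamma\ge1$ in $\Sp$ is at least $\frac\gamma2+4$. Moreover $\int_\Sigma|A|^2\ge 8\pi\gamma$, by \eqref{GB} and since $|\Sigma|\ge4\pi$. Theorem \ref{main} thus has the following consequence~:

\begin{cor}
There is an absolute constant $c>0$ such that every closed embedded minimal surface $\Sigma\subset\Sp$ other than an equator satisfies
$$\mathrm{Index}(\Sigma)\ge c\,|\Sigma|^{1+\delta}\quad\hbox{and}\quad \frac1{|\Sigma|}\int_\Sigma|A|^2\ge c\,|\Sigma|^{\delta}\,.$$
\end{cor}

We follow the tilt excess of $\Sigma$, in the sense of Allard \cite{All}, through all scales, with a weight equal to the number of sheets raised to the power $\delta$. At infinitesimal scales there is a single sheet, and the scale-invariant excess is bounded by $E(\Sigma)$. At unit scale there are about $|\Sigma|$ sheets. Several familiar ideas enter the argument. The smoothing of a varifold by a Gaussian-type kernel goes back to Brakke \cite{Bra}. We treat the smoothed quantities as conditional expectations which evolve with the scale, as in the stochastic localization of Eldan \cite{Eld}. The small exponent is gained by absorption, in the spirit of Widman's hole filling \cite{Wid}. We also use the matrix Harnack inequality of Hamilton \cite{Ham} with its sharp constant.

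\medskip Here is the plan of the paper.

\medskip Section \ref{smoothing} introduces the smoothed quantities, in particular the excess $e$ and a smoothed curvature $\kappa$. In section \ref{monotone}, a weighted div-curl identity shows that the excess decreases with the scale, up to errors of higher order. One of these errors measures the failure of the smoothed tangent planes to be integrable, and it is estimated in section \ref{twist}. All the errors are eventually controlled by $|\kappa|^3$. Section \ref{curvature} bounds $|\kappa|^3$ in turn by the dissipation of the excess, with a factor which is small with $\delta$. The two estimates are combined in section \ref{end}.

\section{Smoothing of the surface by the heat kernel}\label{smoothing}

In view of \eqref{CW}, we assume that $\gamma\ge2$. We let $0<\delta\le\frac14$ and $p=1+\delta$. Constants denoted by $C$, or implied by $O(\cdot)$, depend neither on $\Sigma$ nor on $\delta$. Constants $C_\Sigma$ may depend on $\Sigma$.

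\subsection{The frame and the kernel}

Let $\partial_1,\partial_2,\partial_3$ be an orthonormal left-invariant frame on the group $\Sp$, with
$$[\partial_i,\partial_j]=2\epsilon_{ijk}\partial_k\,,\qquad \nabla_{\partial_i}\partial_j=\epsilon_{ijk}\partial_k\,.$$
These are Killing fields, and $\Delta=\partial_i\partial_i$ is the non-positive Laplacian. All tangent vectors are identified with vectors of ${\mathbb R}^3$ through this frame. Matrices carry the Hilbert--Schmidt norm and scalar product $U:V$.

Let $\nu:\Sigma\to{\mathbb R}^3$ be a unit normal, and let $P=\nu\otimes\nu$ and $\Pi=I-P$. The tangential part of a Killing field is divergence free on a minimal surface. Hence, for every smooth function $f$ on $\Sigma$,
\begin{equation}\label{stat}
\int_\Sigma\nabla^\Sigma f=0\quad\hbox{in }{\mathbb R}^3\,.
\end{equation}
We have $\nabla^\Sigma_i\nu_j=A_{ij}-\epsilon_{ikj}\nu_k$, where $A$ is symmetric and $A\nu=0$. Setting $a_{kl}=\epsilon_{kij}\nabla_i^\Sigma P_{jl}$, we find $a_{kl}\nu_l=\epsilon_{kij}\nabla^\Sigma_i\nu_j=2\nu_k$. Thus
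\begin{equation}\label{aP}
aP=2P\,,\qquad |\nabla^\Sigma P|^2=2\left(|A|^2+2\right).
\end{equation}
The Jacobian of $\nu$ is the Gauss curvature of $\Sigma$. As $\gamma\ge2$, the values of $\nu$ do not all lie in a plane through the origin.

\medskip For $0<s\le4$, let $K_s(x,y)$ be the kernel of $\exp(s\Delta/2)$ on $\Sp$. We always write
$$t=\sqrt s\,,\qquad D_i=t\,\partial_i^x\,,\qquad z=D\log K_s(x,y)\,,\qquad \omega=1+\frac{d(x,y)}t\,.$$
Since $(\partial_i^x+\partial_i^y)K_s=0$, we have $t\,\partial^y_iK_s=-z_iK_s$ and $t\,\partial_j^yz_i=-D_iz_j$. We need three known facts about $K_s$.

The first one is Hamilton's inequality \cite{Ham}, which holds on closed manifolds with non-negative sectional curvature and parallel Ricci tensor~:
\begin{equation}\label{K1}
H:=-s\,\nabla_x^2\log K_s\le I\,.
\end{equation}
Note that $H$ is the symmetric part of $-Dz$. The second one is
\begin{equation}\label{K2}
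|z|\le C\omega\,,\qquad |Dz+I|\le Ct\omega^3\,.
\end{equation}
For $d=d(x,y)\le2$, this is read off from the formula
$$K_s=\frac{\exp(s/2)}{(2\pi s)^{3/2}}\sum_{j\in{\mathbb Z}}\frac{d+2\pi j}{\sin d}\exp\left(-\frac{(d+2\pi j)^2}{2s}\right).$$
For $d\ge2$ we have $t\omega\ge2$, and it follows from the bounds $|\nabla^j\log K_s|\le C_j(\omega/t)^j$ of Stroock and Turetsky \cite{ST}.

Let us write $(x,s)\prec(x',s')$ if $s\le1$, $s'\le4$, $2s<s'<8s$ and $d(x,x')<2\sqrt{s'}$. The Gaussian bounds of Li and Yau \cite{LY} imply
$$C^{-1}t^{-3}\exp\left(-\tfrac{4d^2}{7s}\right)\le K_s\le Ct^{-3}\exp\left(-\tfrac{4d^2}{9s}\right).$$
This gives the third fact: for every $q\ge0$,
\begin{equation}\label{K3}
\omega^qK_s(x,y)\le C_q\,K_{s'}(x',y)\quad\hbox{if }(x,s)\prec(x',s')\,.
\end{equation}

\subsection{The smoothed quantities}

At a point $(x,s)$, we set
$$\rho=\int_\Sigma K_s(x,y)\,dy\,,\qquad \av f=\frac1\rho\int_\Sigma K_s(x,y)f(y)\,dy\,.$$
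Applying \eqref{stat} to $K_sf$, we obtain
\begin{equation}\label{stein}
\av{f\,\Pi z}=t\av{\nabla^\Sigma f}\,,\quad\hbox{and in particular}\quad\av{\Pi z}=0\,.
\end{equation}
The letter $\Omega$ stands for any quantity $C\av{\omega^q}$, where $C$ and $q$ are absolute and may change from line to line. By Jensen's inequality, products and positive powers of such quantities are bounded by quantities of the same kind. We let
$$u=\log(t\rho)\,,\qquad \zb=\av z=Du\,,\qquad v=1+s\Delta u\,,\qquad w=z\times\nu\,.$$
The heat equation for $\rho$ reads
\begin{equation}\label{us}
2s\,\partial_su=v+|\zb|^2\,.
\end{equation}
Up to a constant, $t\rho$ is a weighted count of the sheets of $\Sigma$ seen from $x$ at scale $t$. The mean normal projection, the excess, the smoothed curvature and the twist are
$$M=\av P,\qquad e=\av{|P-M|^2}=1-|M|^2,\qquad \kappa=\av{w\otimes\nu},\qquad h=(\kappa-2tI)M\,.$$
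The matrix $M$ has eigenvalues $0<m_1\le m_2\le m_3$ with sum $1$. We choose measurably a unit eigenvector $n$ for $m_3$, and we set $\mu=m_1+m_2$. Since $e/2=m_1m_2+m_3\mu$,
\begin{equation}\label{mu}
\max\left(\mu/3,\ \mu-\mu^2\right)\le e/2\le\mu\,.
\end{equation}
With $\Pi_n=I-n\otimes n$, we finally define
$$\theta=\left|\av{w\otimes w}-\Pi_n\right|,\qquad r=\min_{|\Lambda|\le|\kappa|}\av{|\Pi_n\nu-\Lambda w|^2},\qquad \cD=r+|\kappa|^3+t^3\,,$$
where $\Lambda$ runs over linear maps from ${\mathbb R}^3$ to $n^\perp$. So $r$ is the part of the excess which is not explained by a common bending of all the sheets. None of the averages above changes if $\nu$ is replaced by $-\nu$ on part of $\Sigma$.

\begin{cl}\label{basic}
The matrix $\kappa$ is symmetric and trace free, and $\kappa=t\av a$. In an orthonormal eigenbasis of $M$,
\begin{equation}\label{bessel}
\sum_{k,l}\frac{\kappa_{kl}^2}{m_l}\le\av{|w|^2}\le2\,,\qquad v\ge\av{|Pz-\zb|^2}\ge\sum_i\frac{1-m_i}{m_i}\,\zb_i^2\,.
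\end{equation}
The functions $|\kappa|$, $|h|$, $\theta$ and $\cD$ are bounded by $C$, and
\begin{equation}\label{compare}
|\kappa|^2\le Ce\,,\qquad e^{3/2}\le C\cD\,,\qquad t\le|\kappa|+|h|\,.
\end{equation}
For every unit vector $n_0$,
\begin{equation}\label{theta}
\theta\le C\av{\omega^2|P-n_0\otimes n_0|}+t\,\Omega\,.
\end{equation}
\end{cl}

\pf The trace of $\kappa$ is $\av{w\cdot\nu}=0$, and its antisymmetric part is given by $\av{w\times\nu}=-\av{\Pi z}=0$. Since $\kappa_{kl}=\epsilon_{kij}\av{(\Pi z)_iP_{jl}}$, \eqref{stein} gives $\kappa=t\av a$.

By \eqref{stein} and \eqref{K1}, $\av{|w|^2}=\av{z\cdot\Pi z}=\av{\Pi:H}\le2$. Therefore
$$v=1+\av{|z|^2-\tr H}-|\zb|^2=\av{(z\cdot\nu)^2}-|\zb|^2+\av{1-H(\nu,\nu)}\,.$$
The last term is non-negative. As $\zb=\av{Pz}=\av{(z\cdot\nu)\nu}$, the first two terms add up to $\av{|Pz-\zb|^2}$. The functions $\nu_i/\sqrt{m_i}$ are orthonormal for $\av{\cdot}$, so Bessel's inequality, applied to $w$ and to $z\cdot\nu$, gives \eqref{bessel}.

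In particular $|\kappa|^2\le2$, and the uniform bounds follow since $r\le\mu$. The first two columns of $\kappa$ are $O(\sqrt\mu)$. They determine $\kappa$, which is symmetric and trace free, so $|\kappa|^2\le Ce$. Next, $\mu=\av{|\Pi_n\nu|^2}\le2r+4|\kappa|^2$, whence $e^{3/2}\le C\cD$. The last part of \eqref{compare} comes from $2tM=\kappa M-h$ and $3^{-1/2}\le|M|\le1$.

Let $P_0=n_0\otimes n_0$. We have
$$w\otimes w=(\Pi z\times n_0)\otimes(z\times n_0)+O\left(\omega^2|P-P_0|\right),$$
while $\av{\Pi z\otimes z}=I-M+O(t\Omega)$ by \eqref{stein} and \eqref{K2}. So the right-hand side of \eqref{theta} bounds $|\av{w\otimes w}-(I-P_0)|$. It also bounds $|n\otimes n-P_0|$, because $n\otimes n$ is a rank one orthogonal projection closest to $M$. \epf

\subsection{Weighted integrals}

We let $\phi=(t\rho)^\delta$ and $W=\rho\phi$. For a function $f(x,s)$, we set
$$I_s(f)=\frac1s\int_{\Sp}fW\,dx\,,\qquad J(f)=\int_0^1I_s(f)\,\frac{ds}s\,.$$
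Since $\int\rho\,dx=|\Sigma|$, H\"older's inequality for $\frac12\le s\le1$ gives
\begin{equation}\label{top}
|\Sigma|^{1+\delta}\le C\,J(t^3)\le C\,J(\cD)\,.
\end{equation}
Our goal is thus to bound $J(\cD)$ by $CE(\Sigma)$. The next claim is the only step where embeddedness is used.

\begin{cl}\label{small}
We have $\limsup_{s\to0}I_s(e)\le CE(\Sigma)$, and $J\left(\theta^3+e^{3/2}+|h|^{3/2}+t^3\right)$ is finite.
\end{cl}

\pf As $\Sigma$ is compact and embedded, it has area at most $4\pi R^2$ in every ball of small enough radius $R$. By the Gaussian upper bound, $\phi\le C$ when $s$ is small enough, depending on $\Sigma$, and $\phi\le C_\Sigma$ for all $s\le 1$. Let $\tilde P$ be a smooth extension of $P$ to $\Sp$ whose normal derivative vanishes on $\Sigma$. Since $e\le\langle|P-\tilde P(x)|^2\rangle$,
$$\int_{\Sp}\rho e\,dx\le\int_\Sigma\int_{\Sp}K_s(x,y)|\tilde P(x)-P(y)|^2\,dx\,dy=s\int_\Sigma|\nabla^\Sigma P|^2+o(s)\,.$$
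With \eqref{aP}, this proves the first assertion.

Let $n_0$ be the normal at a point of $\Sigma$ closest to $x$. Then $|P-n_0\otimes n_0|\le C_\Sigma t\omega$, so that $\sqrt e+\theta\le C_\Sigma t\Omega$ by \eqref{theta}. By \eqref{aP},
\begin{equation}\label{hcov}
h=t\left(\av a\av P-\av{aP}\right),
\end{equation}
hence $|h|\le C_\Sigma t\sqrt e\le C_\Sigma t^2\Omega$. Finally $\int W\Omega\,dx\le C_\Sigma$, so $J(t^3\Omega)$ is finite. \epf

We now record how the weighted integrals evolve. Since $DW=pW\zb$, any smooth vector field $Y$ satisfies
\begin{equation}\label{ibp}
\int W\left(D_iY_i+p\,\zb\cdot Y\right)dx=0\,.
\end{equation}
Taking $Y=f\zb$, we get
\begin{equation}\label{ibp2}
\int W\,\zb\cdot Df\,dx=\int Wf\left(1-v-p|\zb|^2\right)dx\,.
\end{equation}
Let $\cL=s\partial_s-\frac s2\Delta-\zb\cdot D$. If $f$ is a fixed function on $\Sigma$, both $\rho$ and $\rho\av f$ solve the heat equation, so $\cL\av f=0$. By \eqref{us}, $2s\,\partial_sW=(pv+p|\zb|^2-1)W$. Using \eqref{ibp} with $Y=Df$, and then \eqref{ibp2}, we find for every $C^2$ function $f(x,s)$ that
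\begin{equation}\label{evol}
s\frac d{ds}\int Wf\,dx=\int W\left(\cL f+\frac\delta2\,vf-\frac\delta2\,\zb\cdot Df\right)dx\,.
\end{equation}

\section{Almost monotonicity of the excess}\label{monotone}

Let $T=I-M$, and let $\cof M$ be the cofactor matrix of $M$. We denote by $\kappa_l$ and $M_l$ the columns of $\kappa$ and $M$, and we set
$$b=T\zb\,,\qquad \chi=\sum_l\kappa_l\times M_l\,,\qquad G=\frac12\,ev-|b|^2+\zb\cdot(\cof M)\zb\,.$$

\begin{cl}\label{identity}
We have $s\frac d{ds}I_s(e)=I_s(F)$, where
$$F=|\kappa|^2-2t\,M:\kappa-\frac e2-(1-\delta)\left(G-\zb\cdot\chi\right).$$
\end{cl}

\pf We start from $D_iM_{jl}=\av{z_iP_{jl}}-\zb_iM_{jl}$. Since $\av{Pz}=\zb$, it gives $D_jM_{jl}=b_l$. It also shows that the matrix $Q_{kl}=\epsilon_{kij}D_iM_{jl}$ has columns $Q_l=\kappa_l-\zb\times M_l$. With $N=|M|^2I-M^2$, we get
$$|Q|^2=|\kappa|^2+2\,\zb\cdot\chi+\zb\cdot N\zb\,,\qquad M:Q=M:\kappa\,,\qquad\sum_lQ_l\times M_l=\chi+N\zb\,.$$
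The commutation relations give $D_iD_jM_{il}=D_jb_l+2tQ_{jl}$. Hence
$$|DM|^2=|Q|^2+D_iM_{jl}\,D_jM_{il}=|Q|^2+|b|^2-2t\,M:\kappa+D_iY_i\,,$$
where $Y_i=M_{jl}D_jM_{il}-M_{il}b_l$. As $D_jM_{il}=D_iM_{jl}+\epsilon_{jik}Q_{kl}$,
$$Y=-\frac12De+\chi+N\zb-MT\zb\,.$$
Now $\cL e=|DM|^2$. By \eqref{evol} and \eqref{ibp}, $s\frac d{ds}\int We$ is the integral against $W$ of
$$|\kappa|^2-2t\,M:\kappa+(1-\delta)\,\zb\cdot\chi+\zb\cdot\left(T^2-\delta N+pMT\right)\zb+\frac\delta2\,ve+\frac12\,\zb\cdot De\,.$$
By \eqref{ibp2}, we may replace the last term with $\frac e2(1-v-p|\zb|^2)$. One checks on the eigenvalues that $N=T^2-2\cof M$ and $MT-\frac e2I=-\cof M$. So
$$T^2-\delta N+p\left(MT-\tfrac e2I\right)=(1-\delta)\left(T^2-\cof M\right),$$
and the integrand becomes $F+e$. The factor $1/s$ in $I_s$ contributes $-e$. \epf

\begin{cl}\label{pointwise}
We have $G\ge0$ and
$$F\le-\frac1{18}(r+G)+C\left(\theta|\kappa|^2+|\kappa|^3+|h|^{3/2}+t^3\right).$$
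\end{cl}

\pf We work in an orthonormal eigenbasis of $M$ whose third vector is $n$. In the sums over $i$ below, $j$ and $k$ are the two other indices. Since $e/2=m_i(1-m_i)+m_jm_k$ for each $i$, \eqref{bessel} gives
$$G\ge\sum_i\frac{m_jm_k}{m_i}\,\zb_i^2\ge0\,.$$
We have $|\chi_i|=|(m_j-m_k)\kappa_{jk}|$. Therefore
$$|\zb\cdot\chi|\le\sqrt{GZ}\le\frac34G+\frac13Z\,,\quad\hbox{where}\quad Z=\sum_i\frac{m_i(m_j-m_k)^2}{m_jm_k}\,\kappa_{jk}^2\,.$$
Since $M:\kappa=2t+\tr h$, we arrive at
\begin{equation}\label{F1}
F\le|\kappa|^2-4t^2-\frac e2+\frac Z3-\frac G8+Ct|h|\,.
\end{equation}
Note that $t|h|+|h|^2\le C(|h|^{3/2}+t^3)$. There are two cases.

\medskip{\sc Case 1} - Suppose that $12|\kappa|^2\le e$. We have
$$\frac{m_i(m_j-m_k)^2}{m_jm_k}\le m_i(m_j+m_k)\left(\frac1{m_j}+\frac1{m_k}\right)\le\frac e2\left(\frac1{m_j}+\frac1{m_k}\right),$$
so $Z\le e$ by \eqref{bessel} and the symmetry of $\kappa$. Then \eqref{F1} gives $F\le-\frac e{12}-\frac G8+Ct|h|$. This is enough, as $r\le\mu\le\frac32e$.

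\medskip{\sc Case 2} - Suppose that $e\le12|\kappa|^2$, so that $\mu\le C|\kappa|^2$. Let $\hat\kappa$ and $\hat M$ be the upper $2\times2$ blocks of $\kappa$ and $M$, and let $\hat w=\Pi_nw$ and $\hat\nu=\Pi_n\nu$. Since $\av{\hat w\otimes\hat w}\le(1+\theta)I$ and $\av{\hat w\otimes\hat\nu}=\hat\kappa$, the vector $\eta=\hat\nu-(1+\theta)^{-1}\hat\kappa\hat w$ satisfies
$$0\le\av{\eta\otimes\eta}\le U:=\hat M-\frac{\hat\kappa^2}{1+\theta}\,.$$
In particular $r\le\tr U$. From $hn=m_3(\kappa n-2tn)$ we get $|\kappa n-2tn|\le3|h|$. Hence $|\kappa|^2-4t^2\le|\hat\kappa|^2+C(t|h|+|h|^2)$, and by \eqref{mu}
\begin{equation}\label{F2}
|\kappa|^2-4t^2-\frac e2\le-\tr U+\theta|\kappa|^2+\mu^2+C\left(t|h|+|h|^2\right).
\end{equation}

It remains to bound $Z$. For $l=1,2$, we have $\kappa_{3l}^2\le\av{w_3^2}m_l\le\theta m_l$. So the terms $i=1,2$ of $Z$ add up to at most $\theta\mu$. The term $i=3$ is at most $[\hat\kappa,\hat M]_{12}^2/\det\hat M$. This ratio is the same in all orthonormal bases of $n^\perp$, and $[\hat\kappa,\hat M]=[\hat\kappa,U]$. In a basis where $\hat\kappa=\sqrt{1+\theta}\,\mathrm{diag}(\lambda_1,\lambda_2)$, we have
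$$(\lambda_1-\lambda_2)^2U_{12}^2\le(\lambda_1-\lambda_2)^2U_{11}U_{22}\le\left(\lambda_1^2U_{22}+\lambda_2^2U_{11}\right)\tr U\le\det\hat M\,\tr U\,.$$
The ratio is thus at most $(1+\theta)\tr U$. As $\tr U\le\mu$, we obtain $Z\le\tr U+2\theta\mu$. With \eqref{F1} and \eqref{F2}, this gives
$$F\le-\frac23\tr U-\frac G8+C\left(\theta|\kappa|^2+|\kappa|^4+t|h|+|h|^2\right),$$
and the claim follows since $\kappa$ is bounded. \epf

\section{The estimate of the twist}\label{twist}

The identity $aP=2P$ expresses the integrability of the tangent planes of $\Sigma$. By \eqref{hcov}, the twist is then a covariance, and we can follow its production from one scale to the next.

\begin{cl}\label{twistclaim}
We have $J(|h|^{3/2})\le C\,J(|\kappa|^3)^{1/2}J(\cD)^{1/2}$.
\end{cl}

\pf For a function $f(x,s)$, we define
$$(\cP f)(x,s)=\frac1{\rho(x,s)}\int_{\Sp}K_{s/2}(x,x')\,(\rho f)(x',s/2)\,dx'\,.$$
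This is an average with respect to a probability measure. By the semigroup property, $\cP\av f=\av f$ for every fixed function $f$ on $\Sigma$.

As $p\le\frac32$, Jensen's inequality gives $|\cP f|^{3/2}\le\left(\cP|f|^{3/(2p)}\right)^p$. The heat semigroup is a contraction of $L^p(\Sp)$, so
$$\int\left(\rho^p|\cP f|^{3/2}\right)(x,s)\,dx\le\int\left(\rho^p|f|^{3/2}\right)(x,s/2)\,dx\,.$$
Recall that $W=s^{\delta/2}\rho^p$. For the norm $\|f\|=J(|f|^{3/2})^{2/3}$, we deduce that
\begin{equation}\label{contraction}
\|\cP f\|\le2^{(\delta-2)/3}\|f\|\le2^{-7/12}\|f\|\,.
\end{equation}

Let $\alpha=\av a=\kappa/t$. By \eqref{hcov},
$$\frac ht-\cP\left(\frac ht\right)=(\cP\alpha)(\cP M)-\cP(\alpha M)\,.$$
By the Cauchy--Schwarz inequality, the norm of the right-hand side is at most
$$\left(\cP|\alpha|^2\right)^{1/2}\left(\cP|M|^2-|M|^2\right)^{1/2}\le\left(\cP|\alpha|^2\right)^{1/2}e^{1/2}\,.$$
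Thus $|h|\le\sqrt2\,|\cP h|+\sqrt2\left(\cP|\kappa|^2\right)^{1/2}e^{1/2}$, and \eqref{contraction} gives
$$\|h\|\le2^{-1/12}\|h\|+C\,\big\||\kappa|^2\big\|^{1/2}\|e\|^{1/2}\,.$$
By claim \ref{small}, $\|h\|$ is finite, so the first term can be absorbed. We conclude with $e^{3/2}\le C\cD$. \epf

\section{Estimates on the smoothed curvature}\label{curvature}

\subsection{Comparison with a larger scale}

For $s\le1$, we set
$$\cR(x,s)=\frac1{\rho(x,s)}\ \inf_{(x,s)\prec(x',s')}(\rho\cD)(x',s')\,,\qquad \cS=\left(1+v+|\zb|^2\right)\cR\,.$$

\begin{cl}\label{frozen}
The following inequalities hold pointwise~:
\begin{align}
\theta^3&\le C\cR\,,\label{fr1}\\
v|\kappa|^2&\le CG+C(1+v)\cR\,,\label{fr2}\\
|\kappa|\,|(\zb\cdot D)\kappa|&\le C\sqrt{\cS}\left(|D\kappa|+|\kappa|\sqrt v+\sqrt{\cR}\right).\label{fr3}
\end{align}
\end{cl}

\pf We fix $(x,s)\prec(x',s')$ and put a prime on the quantities taken at $(x',s')$. It suffices to prove the inequalities with $\rho'\cD'/\rho$ in place of $\cR$, and in this proof $\cR$ denotes that number. Let $\beta=|\kappa'|+t'$ and $P'=n'\otimes n'$. At each point of $\Sigma$, we choose the sign of $\nu$ so that $\nu\cdot n'\ge0$. We never differentiate $\nu$ below. With $\tau=\nu-P'\nu$, each of $|\nu-n'|$, $|P-P'|$ and $|\Pi n'|$ is at most $\sqrt2\,|\tau|$.

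\medskip{\sc Step 1} - An affine approximation of $\tau$. Call a function $f$ on $\Sigma$ \emph{negligible} if $\av{\omega^q|f|^2}\le C_q\cR$ for every $q$. This property is preserved under multiplication by powers of $\omega$. By \eqref{K3}, $f$ is negligible as soon as $\av{|f|^2}'\le C\cD'$. So $\beta^2$ is negligible, and so is $\beta\tau$ by \eqref{mu} and \eqref{compare}. The same holds for $\tau-\Lambda'(z'\times\nu)$, where $\Lambda'$ achieves the minimum which defines $r'$. Also, by \eqref{K3},
\begin{equation}\label{beta}
\beta^3\,\Omega\le C\cR\,.
\end{equation}

By \eqref{K2}, the $y$-gradient of $z'-\frac t{t'}z$ on $\Sp$ is $O(\omega^3)$. Integrating along a minimizing geodesic from $x$, we get $z'=z_0+\frac t{t'}z+O(t\omega^4)$, with a constant vector $z_0=O(1)$. Let
$$\ell=\Lambda'\left(\left(z_0+\tfrac t{t'}z\right)\times n'\right)=\ell_0+Lz\,,$$
where $\ell_0$ and $L$ are constant, $|\ell_0|+|L|\le C\beta$ and $Ln'=0$. It differs from $\Lambda'(z'\times\nu)$ by $O(\beta\omega|\tau|+\beta^2\omega^4)$. Hence $\tau-\ell$ is negligible. So is $|\tau|^2$, since $|\tau|^2\le2|\tau-\ell|+|\ell|^2$. Moreover, for each fixed $q$,
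\begin{equation}\label{tau}
\av{\omega^q|\tau|^2}\le C\cR+\beta^2\Omega\,.
\end{equation}
By \eqref{theta} and the inequalities $|\kappa|^2\le Ce\le C\av{|\tau|^2}$, we get $\theta+|\kappa|\le C\sqrt\cR+\beta\Omega$. As $\theta$ and $\kappa$ are bounded, \eqref{beta} gives
\begin{equation}\label{cube}
\theta^3+|\kappa|^3\le C\cR\,,
\end{equation}
which contains \eqref{fr1}.

\medskip{\sc Step 2} - Proof of \eqref{fr2}. Let $\xi=Pz-\zb$. We have $\av\xi=0$, $\av{|\xi|^2}\le v$ and $b=\av{(P-P')\xi}$. Up to negligible terms, $P-P'$ equals $\tau\otimes n'+n'\otimes\tau$. Up to negligible terms again, $\tau$ equals $\ell_0+L\Pi z$, because $|LPz|\le C\beta\omega|\tau|$. Therefore
$$|b|\le C\sqrt{v\cR}+C\beta\left|\av{\Pi z\otimes\xi}\right|.$$
Now $\av{\Pi z\otimes\xi}=\av{\Pi z\otimes Pz}$ and $Pz=(z\cdot n')n'+O(\omega|\tau|)$. By \eqref{stein} and \eqref{K2}, $\av{(z\cdot n')\Pi z}=\av{\Pi n'}+O(t\Omega)$. So
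$$\beta\left|\av{\Pi z\otimes\xi}\right|\le C\av{\omega^2\beta|\tau|}+\beta^2\Omega\le C\sqrt\cR\,.$$
We have shown that
\begin{equation}\label{b}
|b|^2\le C(1+v)\cR\,.
\end{equation}
Since $v|\kappa|^2\le Cev\le C(G+|b|^2)$, \eqref{fr2} follows.

\medskip{\sc Step 3} - Proof of \eqref{fr3}. We use an orthonormal basis of ${\mathbb R}^3$ with third vector $n'$, and we write $\zb=\zb_3n'+\zb^\perp$. Then $\zb^\perp=b+(M-P')\zb$ and $|M-P'|^2\le C\cR+\beta^2\Omega$. By \eqref{beta} and \eqref{cube},
\begin{equation}\label{young}
|\kappa|\,\beta^2\Omega\le|\kappa|^3+\beta^3\Omega\le C\cR\,.
\end{equation}
With \eqref{b}, this gives $|\kappa|^2|\zb^\perp|^2\le C\cS$. So the contribution of $\zb^\perp$ to the left-hand side of \eqref{fr3} is at most $C\sqrt\cS\,|D\kappa|$.

We turn to $D_3\kappa$. This matrix is symmetric and trace free, so it is enough to bound its columns of index $l=1,2$. With $\zeta=z_3-\zb_3$, they are
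$$\av{\zeta\,\tau_l\,w}+\av{\tau_l\,(D_3z)\times\nu}\,.$$
Since $D_3z=-n'+O(t\omega^3)$, the second term is bounded by $C\av{|\tau|^2+t\omega^3|\tau|}$, hence by $C\cR+\beta^2\Omega$. In the first term, $\tau_lw$ equals $\ell_l\,\Pi z\times n'$ up to a negligible function. As $\zeta=\xi_3+z\cdot\Pi n'$, we have $\av{\zeta^2}\le2v+C\cR+\beta^2\Omega$. So the negligible function contributes at most $C\sqrt{v\cR}+C\cR+\beta^2\Omega$. For the main part, \eqref{stein} and \eqref{K2} give
$$\left|\av{\zeta\,\ell_l\,\Pi z}\right|\le\left|\av{\ell_l\,\Pi n'}\right|+|L|\left|\av{\zeta\,\Pi}\right|+t\beta\,\Omega\,.$$
Since $\av\zeta=0$, we have $\av{\zeta\,\Pi}=\av{\zeta(P'-P)}$. The right-hand side is thus at most $\beta\Omega\av{|\tau|^2}^{1/2}+\beta^2\Omega\le C\cR+\beta^2\Omega$. Altogether,
$$|D_3\kappa|\le C\sqrt{v\cR}+C\cR+\beta^2\Omega\,.$$
By \eqref{young}, $|\kappa|\,|\zb_3D_3\kappa|\le C|\zb|\sqrt\cR\left(|\kappa|\sqrt v+\sqrt\cR\right)$. This completes the proof of \eqref{fr3}. \epf

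The functions $v$ and $\zb$ are not uniformly bounded. The next claim shows that they only cost powers of $\delta$.

\begin{cl}\label{tails}
We have
$$J(\cR)\le CJ(\cD)\,,\qquad J(v\cR)\le C\delta^{-1/2}J(\cD)\,,\qquad J(\cS)\le C\delta^{-1}J(\cD)\,.$$
\end{cl}

\pf For each $\sigma=2^{-j}$, $j\ge0$, we cover $\Sp$ by balls $B$ of radius $\sqrt\sigma/2$ with bounded overlap. Let $V=2B\times(\sigma/2,\sigma)$ and $V'=B\times(2\sigma,4\sigma)$. We have $(x,s)\prec(x',s')$ for all $(x,s)\in V$ and $(x',s')\in V'$. With $\Phi=\sup_V\phi$, \eqref{K3} and the definition of $\cR$ give
\begin{equation}\label{box}
\Phi\,\sup_V(\rho\cR)\le C\inf_{V'}(W\cD)\,.
\end{equation}
By \eqref{us}, $\phi\,(v+|\zb|^2)=\frac2\delta\,s\,\partial_s\phi$. Hence
$$\int_V\phi\left(v+|\zb|^2\right)dx\,\frac{ds}s\le C\delta^{-1}\Phi\,|B|\,.$$
Let $\psi\ge0$ be supported in $2B$, equal to $1$ on $B$, with $\psi+|D\psi|\le C$. Since $v-1=D_i\zb_i$,
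$$\int\psi\phi\,(v-1)\,dx=-\int\phi\left(D\psi\cdot\zb+\delta\psi|\zb|^2\right)dx\le C\int_{2B}\phi\,|\zb|\,dx\,.$$
Recall that $v\ge0$. By the Cauchy--Schwarz inequality and the previous estimate,
$$\int_{B\times(\sigma/2,\sigma)}\phi\,v\,dx\,\frac{ds}s\le C\delta^{-1/2}\Phi\,|B|\,.$$
We also have the trivial bound $\int_V\phi\,dx\,ds/s\le C\Phi|B|$. We multiply these three estimates by $\sigma^{-1}\sup_V(\rho\cR)$, use \eqref{box}, and sum over $B$ and $\sigma$. This gives the claim with $\int_0^4I_s(\cD)\,ds/s$ in place of $J(\cD)$. For $1\le s\le4$, we have $\rho\le C|\Sigma|$, so $I_s(\cD)\le C|\Sigma|^{1+\delta}\le CJ(\cD)$ by \eqref{top}. \epf

\subsection{The cubic estimate}

\begin{cl}\label{cubic}
We have $J(|\kappa|^3)\le CE(\Sigma)+C\delta^{1/4}J(\cD+G)$.
\end{cl}

\pf Let $\alpha=\av a=\kappa/t$, so that $\cL\alpha=0$ and $\cL|\alpha|^2=-|D\alpha|^2$. By \eqref{evol},
$$s\frac d{ds}I_s(|\kappa|^2)=I_s\left(-|D\kappa|^2+\frac\delta2\,v|\kappa|^2-\delta\,\kappa:(\zb\cdot D)\kappa\right).$$
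By \eqref{fr3}, Young's inequality and \eqref{fr2}, the integrand is at most
$$-\frac12|D\kappa|^2+C\delta^{5/4}\cS+C\delta^{3/4}\left(G+(1+v)\cR\right).$$
We integrate in $s$. By claim \ref{small} and \eqref{compare}, $\limsup_{s\to0}I_s(|\kappa|^2)\le CE(\Sigma)$. With claim \ref{tails}, we get
\begin{equation}\label{quadratic}
I_1(|\kappa|^2)+J(|D\kappa|^2)\le CE(\Sigma)+C\delta^{1/4}J(\cD+G)\,.
\end{equation}

Next, we apply \eqref{evol} to $f=|\alpha|^3$, for which $\cL f\ge-3|\alpha|\,|D\alpha|^2$. Since $v\ge0$, \eqref{ibp2} gives $\int W\zb\cdot Df\le\int Wf$. As $I_s(|\kappa|^3)=t\int Wf$ and $\kappa$ is bounded,
$$s\frac d{ds}I_s(|\kappa|^3)\ge\frac{1-\delta}2\,I_s(|\kappa|^3)-C\,I_s(|D\kappa|^2)\,.$$
Integrating, we obtain $J(|\kappa|^3)\le CI_1(|\kappa|^2)+CJ(|D\kappa|^2)$, and \eqref{quadratic} gives the claim. \epf

\section{The area bound}\label{end}

We now prove theorem \ref{main}. Let
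$$X=J(\cD+G)\qquad\hbox{and}\qquad Y=J(|\kappa|^3)\le X\,.$$
We integrate the identity of claim \ref{identity} over $0<s\le1$ and use claims \ref{small} and \ref{pointwise}. Since $t^3\le C(|\kappa|^3+|h|^{3/2})$ by \eqref{compare}, we obtain
\begin{equation}\label{final}
X\le CE(\Sigma)+C\,J\left(\theta|\kappa|^2+|\kappa|^3+|h|^{3/2}\right).
\end{equation}
The right-hand side is finite by claim \ref{small} and \eqref{compare}, so $X$ is finite.

By \eqref{fr1} and claim \ref{tails}, $J(\theta^3)\le CX$. H\"older's inequality then gives $J(\theta|\kappa|^2)\le CX^{1/3}Y^{2/3}$. With claim \ref{twistclaim}, \eqref{final} becomes $X\le CE(\Sigma)+C\sqrt{XY}$, and therefore
$$X\le CE(\Sigma)+CY\,.$$
Claim \ref{cubic} now yields
$$X\le C_0E(\Sigma)+C_0\,\delta^{1/4}X\,,$$
where $C_0$ depends neither on $\Sigma$ nor on $\delta\in(0,\frac14]$. We fix $\delta$ so that $C_0\delta^{1/4}\le\frac12$. Then $X\le2C_0E(\Sigma)$, and \eqref{top}, \eqref{GB} and \eqref{CW} give
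$$|\Sigma|^{1+\delta}\le CE(\Sigma)\le C(\gamma+1)\,.$$
Theorem \ref{main} is proved. \hfill$\diamondsuit$

\end{document}
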